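# Fully Dynamic Connectivity in $O(\log n\log\log n)$ Amortized Expected Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas data structure for fully dynamic connectivity with $O(\log n\log\log n)$ amortized expected update time and $O(\log n/\log\log\log n)$ worst case query time. It maintains a spanning forest, and the adversary may choose each update after seeing that forest. The best earlier update time was $O(\log n(\log\log n)^2)$, due to Huang, Huang, Kopelowitz, Pettie, and Thorup. A single $\log\log n$ factor now separates the problem from the lower bound of Pătraşcu and Demaine.

## 1. Introduction

A *dynamic connectivity* data structure maintains a simple undirected graph $G$ on $n$ vertices, initially without edges, under three operations.

- $\mathtt{Insert}(u,v)$ adds the edge $\{u,v\}$.
- $\mathtt{Delete}(u,v)$ removes it.
- $\mathtt{Conn?}(u,v)$ reports whether a path joins $u$ and $v$.

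A randomized solution is *Las Vegas* if its answers are always correct and only its running time is subject to chance. Its spanning forest is *public* if the adversary issuing the operations may inspect the forest and adapt to it. We study the amortized update time of Las Vegas structures with a public forest.

**Theorem 1.1.** *There is a Las Vegas data structure that, after $O(n)$ initialization time, maintains a spanning forest of $G$ and answers connectivity queries in worst case time $O(\log n/\log\log\log n)$. Its amortized expected update time is*

*(a) $O(\log n\log\log n)$ against an adaptive adversary who sees the spanning forest and all answers, and*

*(b) $O(\log n(\log\log n)^2)$ against an adversary who sees its entire internal state.*

Part (a) is the new result. Part (b) is the bound of Huang et al. [10], which we retain by falling back on their structure. We do not improve it, because our speedup depends on random bits that the adversary cannot observe, either directly or through running times.

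### 1.1 A Brief History of the Problem

**Worst Case Time.** Frederickson's structure [5], combined with sparsification [4], has deterministic update time $O(\sqrt n)$. Chuzhoy et al. [3] reduced this to $n^{o(1)}$. Kapron, King, and Mountjoy [11] obtained polylogarithmic time with a Monte Carlo structure that assumes an oblivious adversary. Polylogarithmic bounds against adaptive adversaries were proved recently by Meierhans and Probst Gutenberg [12] and by Meierhans, Probst Gutenberg, and Yeh [13].

**Amortized Time.** Henzinger and King [6] achieved $O(\log^3 n)$ expected time, and Henzinger and Thorup [7] achieved $O(\log^2 n)$. Holm, de Lichtenberg, and Thorup [9] matched the latter bound deterministically, and Wulff-Nilsen [16] lowered it to $O(\log^2 n/\log\log n)$. With randomization, Thorup [15] reached $O(\log n(\log\log n)^3)$ and Huang et al. [10] reached $O(\log n(\log\log n)^2)$. To our knowledge this has remained the best bound, even against an oblivious adversary; see [2] for a recent account.

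Pătraşcu and Demaine [14] proved that updates or queries must take $\Omega(\log n)$ time. They also proved that update time $O(t\log n)$ forces query time $\Omega(\log n/\log t)$. The query time in Theorem 1.1 is therefore optimal for its update time.

**Contribution.** We keep the framework of [15, 10]: the edge levels of [9], a hierarchy of components, local trees, shortcuts, and approximate counters. Three changes remove a factor of $\log\log n$.

1. *Bands.* The main bottleneck identified in [10] is that moving one node of the hierarchy updates $\Theta(\log\log n)$ vectors of counters, each $\Theta(\log\log n)$ words long. We divide the levels into $O(\log\log n)$ bands, so that the counters of a band fit in $O(1)$ words. A band follows the hierarchy only across its own levels. Further down it uses Euler-tour trees, which are unaffected by moves at deeper levels. Each move then concerns one band.

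2. *Marks.* An Euler-tour tree is too slow to update at every promotion. We therefore count only a random $1/\log n$ fraction of the edges, and decide from these alone whether to enumerate the rest. Sparse edge samples have been used before to detect cuts [11, 1], and our stopping rule adapts the moving thresholds of [7].

3. *Shortcuts charged by band.* The shortcuts and their packed directories come from [15, 10]. We keep them in a canonical form and analyze them with a potential that counts bands rather than levels.

**Organization of the Paper.** Section 2 fixes notation. Section 3 gives the algorithm and lists the operations it needs. Sections 4–6 implement those operations, Section 7 analyzes the random choices, and Section 8 proves Theorem 1.1.

## 2. Preliminaries

Logarithms are binary, and $n$ exceeds a sufficiently large constant. Put
$$L=\lfloor\log n\rfloor,\qquad \lambda=\lceil\log L\rceil,\qquad h=\lceil L/\lambda\rceil .$$
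Our target is $O(L\lambda)$ time per update.

**The Witness Forest.** We maintain a spanning forest $F$ of $G$, whose edges are called *witness* edges. Queries are answered by the following structure, applied to $F$ with $t(n)=\log\log n$.

**Theorem 2.1** (Henzinger and King [6], as stated in [10])**.** *For any $t(n)=\Omega(1)$, connectivity in a dynamic forest can be maintained with update time $O(t(n)\log n)$ and query time $O(\log n/\log t(n))$.*

**Edge Levels.** Every edge has a *level* in $\{0,\dots,L-1\}$. The level starts at $0$ and changes only by *promotions*, each of which adds one. Let $F_i$ be the forest on all $n$ vertices formed by the witness edges of level at least $i$.

**Invariant 2.2** ([9])**.** *The endpoints of every level-$i$ edge are connected in $F_i$. Every tree of $F_i$ has at most $n/2^i$ vertices.*

**The Hierarchy.** The rooted forest $\mathcal H$ has a node at depth $i$ for each tree of $F_i$, for $0\le i\le L$. Parents are given by containment, so the leaves are the vertices of $G$. Each node stores its number of leaves. The level-$i$ witness edges inside a depth-$i$ node form a spanning tree on its children.

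**Colors and Bands.** There are $2L$ *colors*: $(i,\text{witness})$ and $(i,\text{non-witness})$ for each level $i$. A vertex keeps a list of its edges of each color, and it *has* the colors whose lists are nonempty.

Level $i$ and its two colors belong to *band* $\lfloor i/h\rfloor$. There are at most $\lambda$ bands. A depth or level is a *border* if it is a multiple of $h$ or equals $L$.

### 2.1 Computational Model and Lookup Tables

We use a word RAM with $\Theta(\log n)$-bit words and a source of random words. Sets of colors are bit masks. Tables built in $O(n)$ time let us find the lowest set bit of a mask, convert between masks and packed fields, and operate coordinatewise on $O(L)$ bits of packed $O(\lambda)$-bit fields, all in constant time. Arrays may be allocated without being initialized.

The records of a vertex are built when it first appears in an update. They include its path of $L+1$ nodes in $\mathcal H$ and cost $O(L\lambda)$ time. Edges are located through a balanced search tree. We do not optimize the space.

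## 3. Overview of the Algorithm

**Open Nodes.** An update takes part of $\mathcal H$ apart and reassembles it, so in the meantime a root may have any depth. A root that is not a leaf may be *open*. All other nodes are *closed*, and between updates every node is closed. The following operations change the hierarchy.

- $\mathrm{Open}(x)$ and $\mathrm{Close}(x)$ change the status of a root $x$. A childless open root may also be created.
- $\mathrm{Detach}(y)$ cuts $y$ from its open parent.
- $\mathrm{Attach}(y,x)$ makes the closed root $y$ a child of the open root $x$.
- $\mathrm{Meld}(x,x')$ unites two open roots of equal depth.

**Marks.** Some non-witness edges are *marked*. To *toss* an unmarked edge is to mark it with probability $1/L$, independently of the past.

### 3.1 Insertion

The new edge $\{u,v\}$ receives level $0$. If $u$ and $v$ are already connected, it is a non-witness edge and we toss it. Otherwise it joins $F$, and we open the roots above $u$ and $v$, meld them, and close the result. In both cases we then update the colors of $u$ and $v$.

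### 3.2 Deletion

Let $e=\{u,v\}$ have level $\ell$. We unmark $e$ if necessary, remove it, and update the colors of $u$ and $v$. For a non-witness edge nothing more is needed.

If $e$ was a witness edge, let $x_0,\dots,x_\ell$ be the common ancestors of $u$ and $v$. For $j=0,\dots,\ell$ we open $x_j$ and, if $j<\ell$, detach $x_{j+1}$. We then run *rounds* $i=\ell,\ell-1,\dots,0$ until a replacement for $e$ is found.

At the start of round $i$, the node $x_i$ is an open root whose children are trees of $F_{i+1}$. The level-$i$ witness edges join these children into two groups, one containing $u$ and the other containing $v$.

#### 3.2.1 Establishing Two Components

**Step 1.** Explore the two groups in alternation until one is complete. If it holds more than half the leaves of $x_i$, complete the other as well. Let $S$ be a completed group holding at most half the leaves.

**Step 2.** Detach the members of $S$. If there is only one, call it $z$. Otherwise open them, meld them into one node $z$, and close $z$. Promote the $|S|-1$ level-$i$ witness edges inside $z$.

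#### 3.2.2 Finding a Replacement Edge

A *candidate* is a level-$i$ non-witness edge with an endpoint in $z$. It is *internal* if both endpoints are in $z$, and *crossing* otherwise. By Invariant 2.2, the crossing candidates are exactly the level-$i$ edges that reconnect the two trees of $F$ separated by the deletion.

**Step 3 (the sampling test).** While some candidate is marked, draw a marked candidate uniformly at random and unmark it. Let $X_t$ be the number of crossing edges among the first $t$ draws. The test *stops* as soon as
$$X_t\ge\theta_t\,t,\qquad\text{where }\ \theta_t=\tfrac34-\tfrac12t^{-1/4}.$$
Since $\theta_t>0$, a crossing edge has then been drawn. Take it as the replacement and skip Step 4.

**Step 4 (enumeration).** If the test ran out of marks without stopping, list all candidates through their endpoints in $z$. Those seen twice are internal; promote and toss each of them. If there are crossing candidates, take the first as the replacement and toss the others.

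#### 3.2.3 Iteration and Conclusion

**Step 5.** If no replacement was found, attach $z$ to a new open root $y$ at depth $i$, and close $y$ and $x_i$. If $i>0$, attach both to $x_{i-1}$ and begin round $i-1$.

If a replacement $f$ was found, it joins $F$ at level $i$. Attach $z$ to $x_i$ and close $x_i$. For $j=i-1,\dots,0$, attach $x_{j+1}$ to $x_j$ and close $x_j$. Finally, update the colors at the endpoints of $f$.

### 3.3 The Backbone of the Data Structure

**Lemma 3.1.** *The algorithm can be supported with the following amortized costs.*

1. *Finding a parent, creating a root, Open, Detach, Meld, and Attach cost $O(\lambda)$ each. Attaching a node whose depth is a border costs $O(L)$.*
2. *The Close calls of one update cost $O(L\lambda)$ in total.*
3. *Adding or removing a color at a leaf whose root is closed costs $O(L\lambda)$.*
4. *Suppose a closed root has $k$ leaves of color $c$. We can list them, give a color $c'$ to a subset $X$ of them, and remove $c$ from any subset of them, at cost $O(\lambda(k+1))$. There is an extra cost of $O(L|X|)$ if $c$ and $c'$ lie in different bands.*
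5. *Step 1 costs $O(\lambda|S|)$.*
6. *Marking or unmarking an edge costs $O(L\lambda)$. The counters for the marks add $O(L\lambda)$ to each change of $F$, and $O(L)$ to each promotion of a witness edge to a border level.*
7. *Testing for a marked candidate costs $O(1)$, or $O(L)$ if $i+1$ is a border. Drawing one and deciding whether it is crossing costs $O(L\lambda)$ in expectation. The draw is exactly uniform in every state of the data structure.*

*The marks affect the graph, the levels, and the hierarchy only through the outcomes of the tests and draws in item 7.*

Section 5 proves items 1–5 without the counters. Section 6 adds the counters and proves items 6 and 7.

## 4. Local Trees

A node keeps its children in a *bag*, which is a variant of Thorup's local tree [15]. A bag has at most $n$ members, each carrying a vector of nonnegative integers. There are two formats, each with a rounding function $r$.

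- *Capped* vectors have $2L$ coordinates, and $r(a)=\min(a,2)$.
- *Floating* vectors have $h$ coordinates of size $n^{O(1)}$. Here $r(a)$ is the least integer that is at least $a$ and has at most $\lambda+1$ significant bits. Thus $a\le r(a)\le(1+1/L)a$.

In both formats $r$ is monotone, a coordinate takes $O(L^2)$ values, and a vector fits in $O(1)$ words. The rounded sum of two vectors takes constant time.

**Lemma 4.1.** *Bags support the following operations.*

1. *Create a bag, insert or delete a member, or unite two bags, in $O(\lambda)$ amortized time. In particular, a member's vector can be replaced in this time.*
2. *Find the bag of a member, or report the next member that is nonzero in a given coordinate, in $O(\lambda)$ time.*
3. *Return a* total *in $O(1)$ time. A capped total is the true sum capped at $2$. A floating total lies between the true sum and $(1+1/L)^{O(\lambda)}$ times that sum.*
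4. *Given a coordinate with floating total $\sigma>0$, return each member with probability exactly its value divided by $\sigma$, and fail with the remaining probability. This takes $O(\lambda)$ expected time.*

*Proof.* The members are the leaves of *blocks*. A block is a binary tree of height $O(\lambda)$ in which each inner node stores the rounded sum of its children.

One block is *active*. It is an AVL tree and receives all insertions. When it has at least $L^3$ leaves it is *frozen*, and an empty active block replaces it. Deleting a member of a frozen block sets its vector to zero and recomputes its ancestors, without changing the shape of the block. The values at a frozen root therefore never increase. A frozen block is discarded when it has no members left.

A bag with frozen blocks has a *header*. For each coordinate, the header distributes the frozen blocks with a nonzero root value $a$ into $O(L)$ arrays according to $\lfloor\log a\rfloor$. A balanced tree over these arrays stores exact sums. Changing one coordinate of one block takes $O(\lambda)$ amortized time. The header also keeps the rounded grand sums as a packed vector, and the total of the bag is the rounded sum of this vector and the active root.

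Each block root points to its header or its bag, and each header points to its bag. Operations 2 and 3 follow.

For operation 4, descend from the total. At each node, enter a child with probability equal to the child's value divided by the node's value, and fail with the remaining probability. In an array of the header, pick uniformly random blocks and accept each with probability $a/2^{\lfloor\log a\rfloor+1}$, until one is accepted. This takes $O(1)$ expected trials and selects a block in exact proportion to its value. The probabilities telescope as required.

To unite two bags, concatenate their active blocks and freeze the result if necessary. Then move the frozen blocks of the bag with fewer of them into the other header, at cost $O(L\lambda)$ per block.

To pay for these moves, let each frozen block hold $\log(n/b)$ tokens, where $b$ is the number of frozen blocks in its bag. Each move releases at least one token. Freezing a block requires at most $\log n$ new tokens. Discarding one requires $(b-1)\log\frac b{b-1}<2$ new tokens.

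Over its lifetime, a frozen block is thus charged $O(L^2)$ for creating a header and $O(L^2\lambda)$ for tokens. Its root coordinates decrease $O(L\cdot L^2)$ times in all, at cost $O(\lambda)$ each. The resulting $O(L^3\lambda)$ is shared among the at least $L^3$ insertions that filled the block. ∎

## 5. Shortcut Infrastructure

### 5.1 Runs, Pieces, and Handles

For a color $c$, let $T_c$ be the subforest of $\mathcal H$ consisting of the leaves of color $c$ and their ancestors. A node is *$c$-passing* if it is closed and has exactly one child in $T_c$. The *body* of a downward path consists of all its nodes except the last.

A *$c$-run* is a maximal downward path in $T_c$ whose body is $c$-passing. A run may be a single node. The runs partition the nodes of $T_c$. Under a closed root with $k$ leaves of color $c$ there are at most $2k$ runs.

A *dyadic path of power $q$* is a downward path from depth $a2^q$ to depth $(a+1)2^q$, for an integer $a$. Those of power $0$ are the edges of $\mathcal H$. Those of positive power are called *shortcuts*, and each has an upper and a lower *half*. The maximal dyadic subpaths of any downward path partition its edges, and there are at most two of each power.

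Let $\nu(d)$ be the largest $q\le\log L$ such that $2^q$ divides $d$. A dyadic path starting at depth $d$ has power at most $\nu(d)$, and $\sum_{d<L}(1+\nu(d))=O(L)$.

The *$c$-pieces* are the maximal dyadic subpaths of the $c$-runs, together with the edges of $T_c$ between runs. They partition the edges of $T_c$.

**Stored Shortcuts.** Certain shortcuts are *stored*, and edges always count as stored. We maintain three rules.

- Every piece is stored.
- Both halves of a stored shortcut are stored.
- No stored shortcut has an open node in its body.

The record of a shortcut gives its top, middle, and bottom nodes, its halves, and the mask of colors for which it is a piece. The bottom node indexes it by power, and the top node keeps it in a list for that power. Only Open removes stored shortcuts. When a shortcut is stored, it prepays $O(\lambda)$ toward its removal if its power is $1$, and $O(1)$ otherwise.

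**Information at Nodes.** Each non-leaf node $x$ keeps its children in a capped bag. Coordinate $c$ of a child $y$ is $1$ if the edge $xy$ is a $c$-piece, and $0$ otherwise.

For the pieces that are shortcuts, every node has two *directories*, as in [10]. They map a color to the piece starting at the node and to the piece ending there. A directory consists of $2L$ slots for shortcuts, a bitmap of free slots, a mask of the colors present, and a packed array giving an $O(\lambda)$-bit slot number for each color. For each power, the node also keeps the mask of colors whose outgoing piece has that power. A new node takes $O(\lambda)$ time to create, since the slots need no initialization.

Let $\beta(M)$ be the number of bands that meet a set $M$ of colors. The slot numbers for one band occupy $O(1)$ words. Adding $M$ to a stored shortcut, or removing it, therefore takes $O(1+\beta(M))$ time. For an edge the same task is a bag update and takes $O(\lambda)$ time.

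Starting from an endpoint of any piece of a run, we can collect the whole run in $O(\lambda)$ time. Each shortcut costs one directory lookup, and the run has at most two pieces that are edges. A closed node with no outgoing $c$-shortcut is passing exactly when its bag total in coordinate $c$ is $1$, so we recognize the ends of the run with $O(1)$ further bag operations.

**Handles.** A *handle* of a path is the list of its maximal dyadic subpaths, all of them stored. Descending through halves gives a handle of any subpath in $O(\lambda)$ time.

Handles of consecutive paths with closed bodies can be *concatenated* in $O(\lambda)$ time. Repeatedly replace two adjacent halves of a shortcut by that shortcut, storing it if necessary. Every shortcut so formed contains the junction in its interior, so at most one per power is stored.

Given the handle of a run, we can *write* or *erase* the run in $O(\lambda)$ time, by adding or removing its color on each element.

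### 5.2 Changing Colors

**Lemma 5.1.** *Let $v$ be a leaf whose root is closed. A color $c$ can be removed from $v$ in $O(\lambda)$ time. Given a handle of the path from the root to $v$, it can be added in $O(\lambda)$ time.*

*Proof.* To remove $c$, erase the run ending at $v$. If its top has a parent $p$, also remove $c$ from the edge to $p$. If $p$ has become passing, erase the run ending at $p$, the remaining edge below $p$, and the run below that edge. Concatenate their handles and write the result.

To add $c$, we must find the lowest ancestor $p$ of $v$ in $T_c$. If the root is not in $T_c$, we simply write the given path. Otherwise, call a node *visible* if a $c$-piece starts at it, which can be tested in constant time. A non-leaf node of $T_c$ is visible unless it is interior to a piece.

Every dyadic range of depths in this tree lies within the range of one element of the handle. The endpoints of these elements are therefore not interior to pieces. Hence a scan finds the element $s$ whose top is in $T_c$ and whose bottom is not. Repeatedly replace $s$ by its lower half if its middle node is visible, and by its upper half otherwise. Stop when $s$ is an edge, and let $x$ be its top.

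We claim that $p$ lies in the body of a piece starting at $x$. As long as every invisible middle node encountered is outside $T_c$, the top of $s$ is visible and its bottom is outside $T_c$. If this persists to the end, then $p=x$.

Otherwise, consider the first invisible middle node that lies in $T_c$. It is interior to a piece $s^*$, whose range of depths must contain that of the current $s$. The top of $s$ is visible, so $s^*$ starts there. The bottom of $s^*$ is at least as deep as the bottom of $s$, which is outside $T_c$, so it is not an ancestor of $v$. Thus $p$ is in the body of $s^*$. All later middle nodes are interior to $s^*$, so $x$ is the top of $s^*$. This proves the claim.

If $x$ is not passing, then $p=x$. If it is passing, take the piece starting at $x$ and the subpath toward $v$ with the same range of depths. Descend through their halves simultaneously to find their last common node, which is $p$. Erase the run through $p$, and write back its part ending at $p$, the edge below $p$, and its remainder.

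In either case, finish by adding $c$ to the edge from $p$ toward $v$ and writing the run from there to $v$. ∎

**The Potential.** Let $\Phi$ be the number of pairs $(s,B)$ such that $s$ is a shortcut contained in a run of some color of band $B$. Initially $\Phi=0$. Each unit of $\Phi$ pays for a constant amount of time.

Removing a color from a leaf raises $\Phi$ by at most $\lambda$. Indeed, every shortcut newly contained in a run uses the edge below $p$ in the proof above, and there is at most one of each power. Adding a color raises $\Phi$ by at most $L$, since all the new shortcuts lie on the path to that leaf.

*Proof of Lemma 3.1(3).* Build a handle by climbing from the leaf and concatenating one edge at a time. Then apply Lemma 5.1. ∎

*Proof of Lemma 3.1(4).* Traverse the $c$-runs below the root depth first, keeping a handle of the path from the root to the current node. This yields the $k$ leaves, each with a handle, in $O(\lambda(k+1))$ time. Apply Lemma 5.1, performing the additions before the removals. The removals raise $\Phi$ by at most $k\lambda$, and the additions raise it by at most $L|X|$.

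Now suppose $c$ and $c'$ share a band $B$. Let $s$ be a shortcut for which the additions create the pair $(s,B)$. It lies on the path to a leaf of $X$, and hence in $T_c$. It lies in no $c$-run, since otherwise the pair would already have been counted. Some node in its body therefore has at least two children in $T_c$.

There are fewer than $k$ such nodes below the root, counting the root itself. Each belongs to one $c'$-run, and so to the body of at most one shortcut of each power within a $c'$-run. The additions thus raise $\Phi$ by at most $k\lambda$. ∎

### 5.3 Structural Changes

*Proof of Lemma 3.1(1).* An open root is never passing, so Detach, Attach, and Meld alter no run of positive length and no stored shortcut. Each is a single bag operation, as is finding a parent. Attach needs the color set of a closed root, which is available from its outgoing directory and its bag total, or directly if it is a leaf.

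To open a root $x$, process the stored shortcuts starting at $x$ in order of decreasing power. For each such $s$, move its mask $M$ to both halves and remove $s$. No other stored shortcut has $x$ in its body, since $x$ is a root. A piece starting at $x$ is thereby replaced by its first edge and a sequence of lower halves. These are precisely the new pieces.

Processing $s$ costs $O(1+\beta(M))$, plus $O(\lambda)$ if its power is $1$. Before the operation $s$ lay in a $c$-run for every $c\in M$, and afterwards it lies in no run. So $\Phi$ falls by $\beta(M)$, and the rest of the cost was prepaid. Scanning the lists takes a further $O(\lambda)$ time. ∎

**Closing a Node.** Let $x$ be an open root at depth $d$. Let $\mathcal P_q$ consist of the dyadic paths of power $q$ that start at $x$ and will lie in a run once $x$ is closed. For $s\in\mathcal P_q$, let $M(s)$ be the set of colors of those runs.

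The colors for which $x$ becomes passing are those with bag total $1$. To find $\mathcal P_0$, repeatedly pick one of these colors, look up its child, and discard all colors of that child.

For $q=1,\dots,\nu(d)$, we obtain $\mathcal P_q$ from $\mathcal P_{q-1}$ as follows. Let $s\in\mathcal P_{q-1}$ end at a non-leaf node $m$. Let $N$ be the set of colors in $M(s)$ for which $m$ is passing and the piece starting at $m$ has power $q-1$. We read $N$ from the bag total of $m$ if $q=1$, and from its mask for power $q-1$ otherwise. While $N$ is nonempty:

1. Pick a color in $N$ and look up its piece $s'$ starting at $m$.
2. Store the shortcut $ss'$.
3. Move all colors of $N$ carried by $s'$ from $s$ and $s'$ to $ss'$, and remove them from $N$.

This finds all of $\mathcal P_q$. Indeed, every dyadic path properly containing the lower half of a member of $\mathcal P_q$ starts at $x$, so that lower half is still a piece when stage $q$ begins.

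Including prepayments and the increase in $\Phi$, Close costs $O(\lambda)$ plus the following for each $s\in\mathcal P_q$:
$$O(\lambda)\ \text{ if } q\le1,\qquad\qquad O(\beta(M(s)))\ \text{ if } q\ge2 .$$

*Proof of Lemma 3.1(2).* Every node closed during an update of $\{u,v\}$ is an ancestor of $u$ or $v$. Assign each call to such a vertex $w$, and fix $w$. At most two calls assigned to $w$ occur at each depth.

In a call at depth $d$, at most $1+\nu(d)$ members of $\bigcup_q\mathcal P_q$ lie on the path to $w$. Each costs $O(\lambda)$, because $\beta(M)\le\lambda$. Together with the fixed cost of each call, they contribute $O(L\lambda)$.

For every other $s\in\mathcal P_q$, charge each color in $M(s)$ an amount $O(\lambda)$ if $q\le1$, and $O(1)$ otherwise. This suffices because $\beta(M)\le|M|$.

Fix a color $c$ of level $j$. Between the first and last Close, its leaves change only in Steps 2 and 4 of rounds $j$ and $j-1$. The calls therefore fall into at most three periods, during each of which these leaves are fixed.

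Suppose $c$ is charged for $s\in\mathcal P_q$ when $x$ is closed at depth $d$. The last node of $s$ that is an ancestor of $w$ is $c$-passing, and its child in $T_c$ is not an ancestor of $w$. It is therefore the lowest ancestor of $w$ in $T_c$. Its depth $\delta$ satisfies
$$d\le\delta<d+2^q .$$

For the rest of the update, the subtrees of the children of $x$ keep their shape, and $x$ can only gain leaves by being melded. Hence $\delta$ is the same for all charges to $c$ in one period. Given $\delta$ and $q$, only one multiple $d$ of $2^q$ satisfies the displayed inequality. So $c$ is charged at most twice for each power in each period, which totals $O(\lambda)$. There are $2L$ colors. ∎

### 5.4 Establishing Two Components

*Proof of Lemma 3.1(5).* Let $c=(i,\text{witness})$. Form an auxiliary graph whose vertices are the $c$-runs strictly below $x_i$. Two runs are adjacent if an edge of $T_c$ joins them, or if a level-$i$ witness edge joins their bottom leaves.

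This graph is a forest. A group of $g\ge2$ children of $x_i$ corresponds to one of its trees, which has $O(g)$ vertices. A child outside $T_c$ is a group by itself.

Each step of a depth-first search in this graph takes $O(\lambda)$ time, using Section 5.1 and Lemma 4.1(2). The members of a group are found as tops of runs. Since the two searches alternate, neither takes more than $O(|S|)$ steps. ∎

## 6. Approximate Counters

For each border $d>0$, we represent the trees of $F_d$ as Euler-tour trees [6] built on AVL trees. They serve the band containing level $d-1$. The leaf for a vertex holds a floating vector that counts, rounded up, its marked edges at each level of that band. Every inner node holds the rounded sum of its children. Linking, cutting, changing a leaf, and finding a root each take $O(L)$ time. A vertex also keeps its marked edges of each level in a dynamic array.

Each node $x$ of $\mathcal H$ at depth $d\ge1$ has one vector, for the band containing level $d-1$.

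- If $d$ is a border, it is the vector at the root of the Euler-tour tree corresponding to $x$. We reach that root in $O(L)$ time from a representative vertex stored at $x$. Whenever a node is closed, it takes $u$ or $v$ as its representative.
- Otherwise, $x$ keeps its children and their vectors in a second, floating bag, and its vector is the total of that bag. The children's vectors concern the same band.

**Maintenance.** Detach, Attach, and Meld are repeated in the floating bags. This stays within Lemma 3.1(1), where the $O(L)$ term pays for reading the vector of a node at a border.

A deleted witness edge is cut from the at most $\lambda$ forests containing it once $x_0,\dots,x_\ell$ have been separated. A replacement edge is linked into its forests at the beginning of Step 5. A witness edge promoted to a border level $d$ is linked into $F_d$ during Step 2. In all three cases the corresponding nodes of $\mathcal H$ are roots, so no bag is left with an outdated vector.

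To mark or unmark an edge, let $d$ be the first border above its level. For each endpoint, update its leaf in the Euler-tour tree of $F_d$ and climb to its ancestor at depth $d$ in $\mathcal H$. Continue upward, replacing vectors in floating bags, for as long as there is a parent whose depth is not a border. This takes $O(L\lambda)$ time and proves Lemma 3.1(6).

**Sampling.** In round $i$, the vector of $z$ has a coordinate for level $i$; call its value $\sigma$. It is obtained from the counts at the vertices of $z$ through $O(L+h\lambda)=O(L)$ nested roundings. Hence $\sigma$ is at least the number of endpoints of marked candidates in $z$, and at most $(1+1/L)^{O(L)}=O(1)$ times that number. In particular, $\sigma=0$ exactly when no candidate is marked.

To attempt a draw, descend from $z$ through at most $h$ floating bags using Lemma 4.1(4). Continue through an Euler-tour tree by the same rule. At a vertex with rounded count $a$, select each of its marked level-$i$ edges with probability $1/a$, and otherwise fail. Every endpoint of a marked candidate in $z$ is selected with probability exactly $1/\sigma$.

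Climb from the other endpoint to determine whether the selected edge is internal. If it is, reject it with probability $1/2$. Every marked candidate is now accepted with the same probability $1/\sigma$.

An attempt takes $O(L\lambda)$ expected time and succeeds with probability $\Omega(1)$. Repeating until success proves Lemma 3.1(7). Nothing in Section 5 reads a mark or a counter, so the last assertion of Lemma 3.1 also holds.

## 7. Analysis of the Sampling Test

Enumeration is wasteful when it encounters many crossing edges, because they cannot be promoted. Every such edge, apart from the replacement, is tossed again. It therefore suffices to bound the number of tosses.

For the analysis, generate the draws of Step 3 by giving each marked candidate an independent exponential clock of rate $1$. Edges are drawn in the order in which their clocks ring. This is the correct distribution by Lemma 3.1(7).

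The *history* consists of the adversary's random bits, the updates, and the edges drawn together with their ringing times. It also records when a test runs out of marks. It determines the forest, the levels, the hierarchy, and the next update.

**Lemma 7.1.** *Conditioned on the history at the start of any sampling test, the edges are marked independently, each with probability at most $1/L$.*

*Proof.* We use induction. Tosses and deletions clearly preserve the property. Consider a test that draws $f_1,\dots,f_t$ at times $\tau_1<\dots<\tau_t$. Put $\tau=\tau_t$ if it stops, and $\tau=\infty$ if it runs out of marks.

Let $b_f\in\{0,1\}$ indicate whether the candidate $f$ was marked. The likelihood of the observed record is
$$\prod_{j=1}^t b_{f_j}e^{-\tau_j}\prod_{f\text{ not drawn}}e^{-\tau b_f},$$
where $\infty\cdot0=0$. It has one factor for each candidate, so conditioning preserves independence. For an undrawn edge, the factor can only lower the probability of being marked. The drawn edges are unmarked by the test. ∎

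**Lemma 7.2.** *Fix any set of marked candidates. Let $D$ be the number of draws if the test stops, and $0$ otherwise. Then $\mathbb E[D]=O(1)$.*

*Proof.* Let $\rho$ be the fraction of the marked candidates that are crossing. Hoeffding's inequality for sampling without replacement [8] gives
$$\Pr\big[\,|X_s/s-\rho|\ge\delta\,\big]\le2e^{-2s\delta^2}.$$
Here we imagine the draws continuing after the test stops.

Suppose the test stops at draw $t\ge2$, and let $s=\lfloor t/2\rfloor\ge t/3$. Then $X_t/t\ge\theta_t$ and $X_s/s<\theta_s$, while
$$\theta_t-\theta_s\ge\tfrac12(2^{1/4}-1)\,t^{-1/4}\ge t^{-1/4}/12 .$$
One of $X_s/s$ and $X_t/t$ therefore differs from $\rho$ by at least $t^{-1/4}/24$. This has probability at most $4e^{-\sqrt t/864}$. Thus $\mathbb E[D]\le1+\sum_{t\ge2}4te^{-\sqrt t/864}=O(1)$. ∎

**Lemma 7.3.** *During the first $U$ updates, the expected number of marks created is $O(U)$, and the expected number of tosses is $O(UL)$.*

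*Proof.* The number of tosses is bounded, and each creates a mark with probability $1/L$. So the second expectation is exactly $L$ times the first. We count the marks according to what becomes of them.

At most $U$ marks disappear when their edge is deleted or survive to the end, since each inserted edge contributes at most one. Every other mark is drawn in some test.

Call a round *decisive* if it has a crossing candidate. This is determined by the history before its test. A decisive round always finds a replacement, so each deletion has at most one. Only the test of a decisive round can stop. By Lemma 7.2, the tests that stop draw $O(U)$ marks in expectation.

It remains to count the marks drawn by tests that lead to enumeration. For a given round, let $Q$ be the number of internal candidates, and let $Y$ be the number of these that are marked when the test begins. Let $I$ indicate that Step 4 is executed. If $I=1$, the stopping condition failed at the last draw, if there was one. Since $\theta_t<3/4$, the test drew at most $4Y$ marks.

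Condition on the history before the test, and put $\mu=Q/L$. By Lemma 7.1, $Y$ is a sum of independent indicators with mean at most $\mu$. If the round is not decisive, then $I=1$ and $\mathbb E[YI]\le\mu$.

If it is decisive, we use $YI\le2\mu I+\max(Y-2\mu,0)$. The last term has expectation at most
$$\mathbb E\big[2^{\,Y-2\mu}\big]\le e^{\mu}4^{-\mu}\le1 .$$
In both cases,
$$\mathbb E[YI]\le\frac2L\,\mathbb E[QI]+\mathbf 1[\text{the round is decisive}].$$

Summed over all rounds, $QI$ counts promotions of non-witness edges, of which there are at most $UL$. At most $U$ rounds are decisive. Hence $\mathbb E\big[\sum YI\big]\le3U$, and these tests draw at most $12U$ marks in expectation. ∎

## 8. Proof of Theorem 1.1

**Correctness.** Insertions clearly preserve Invariant 2.2. In round $i$ of a deletion, $z$ has at most $n/2^{i+1}$ leaves. It becomes a tree of $F_{i+1}$, and it contains both endpoints of every edge promoted in that round. If $i=L-1$, then $z$ is a single vertex and nothing is promoted.

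A round ends without a replacement only after Step 4 has verified that no level-$i$ edge crosses. The tree path of every level-$i$ edge then avoids the deleted edge, so its endpoints remain connected in $F_i$. If round $i$ does find a replacement, the trees of $F_j$ for all $j\le i$ regain their former vertex sets.

Invariant 2.2 therefore holds after every update, whatever the random choices. In particular $F$ spans $G$, and Theorem 2.1 answers queries correctly within the stated time.

**Part (a).** Consider the first $U$ updates. We divide the costs of Lemma 3.1 into four classes.

1. *Each update pays $O(L\lambda)$.* This covers the forest of Theorem 2.1, the changes of $F$ in the Euler-tour trees, $O(1)$ individual color changes, the dismantling and reassembly of a path, and all Close calls. It also covers an overhead of $O(\lambda)$ per round, and of $O(L)$ for each of the $O(\lambda)$ rounds in which $i$ or $i+1$ is a border.

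2. *Each promotion pays $O(\lambda)$, and a further $O(L)$ if the new level is a border.* Steps 1 and 2 are covered by their $|S|-1$ promotions, and the internal edges of Step 4 are covered by theirs. The leaves are listed and recolored by Lemma 3.1(4), and their number is at most twice the number of edges examined. An edge is promoted fewer than $L$ times and enters at most $\lambda$ bands, so it pays $O(L\lambda)$ in all.

3. *Each toss pays $O(\lambda)$.* This covers the crossing edges examined in Step 4, except for the replacement, which falls in class 1.

4. *Each mark pays $O(L\lambda)$ in expectation.* This covers its creation, the draw that may select it, and its removal.

The first two classes total $O(UL\lambda)$. By Lemma 7.3, so do the last two in expectation. This proves the bound in (a) for the structure described so far.

**Part (b).** We now add a fallback that preserves (a). Divide the updates into epochs of lengths $1,2,4,\dots$. At the start of the epoch of length $2^k$, the graph has fewer than $2^k$ edges. Insert them into a fresh copy of our structure, witness edges first, so that $F$ is unchanged. Stamping vertex records with the epoch number avoids any $\Theta(n)$ restart cost. The structure of Theorem 2.1 is shared by all copies and is informed of changes only when an update completes.

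Allow the copy $2^kL\lambda^2$ steps. If it exceeds this budget, abandon it. Insert the graph as it stood before the current update into a fresh copy of the structure of [10], again with witness edges first, and use that copy for the rest of the epoch. The main theorem of [10] gives a Las Vegas structure that starts from the empty graph, maintains a spanning forest, and has amortized expected update time $O(L\lambda^2)$ even against an adversary who sees its state.

Every epoch therefore costs $O(2^kL\lambda^2)$ in expectation against such an adversary. Summing over the epochs begun so far proves (b).

Against the adversary of (a), our copy needs $O(2^kL\lambda)$ steps in expectation. By Markov's inequality it exceeds its budget with probability $O(1/\lambda)$. The fallback thus adds only $O(2^kL\lambda)$ to the expected cost of the epoch, and (a) continues to hold. ∎

## 9. Conclusion

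With a public spanning forest, the amortized Las Vegas complexity of dynamic connectivity lies between $\Omega(\log n)$ and $O(\log n\log\log n)$ per operation. The remaining factor arises in three separate places in our structure: the height of a block, the number of pieces in a run, and the number of bands. Reaching $O(\log n)$ by this route would require removing all three. It also remains open whether $O(\log n\log\log n)$ is attainable against an adversary who sees the whole internal state.
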